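# The toroidal $n$-queens problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The toroidal $n$-queens problem in dimension $d$ asks for the number $T_d(n)$ of ways to place $n^{d-1}$ non-attacking queens on $\mathbb Z_n^d$. Halberstam, Lee and Schildkraut recently showed that $T_d(n)>0$ exactly when every prime factor of $n$ exceeds $2^d$, and Bowtell and Keevash counted the configurations when $d=2$. We show that $T_d(n)=((1+o(1))ne^{-(3^d-3)/2})^{n^{d-1}}$ for these $n$ in every dimension. We also settle Nudelman's problem on hyperplane queens for large $n$, and for squarefree $n$ we determine the order of the number of missing queens when no full configuration exists. These all follow from our main result, a local–global principle: a fixed number of equal-sized subgroups of a large finite abelian group, with small pairwise intersections, have a common transversal whenever they have one with integer weights. The proof combines a random greedy count with an absorber built from sparsification and lattice duality, which needs no description of the divisibility conditions.

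## 1. Introduction

### 1.1 The toroidal $n$-queens problem

The problem of placing eight non-attacking queens on a chessboard goes back to Bezzel in 1848, and the survey of Bell and Stevens [4] describes the many variants studied since. In the toroidal variant the board is $\mathbb Z_n^2$. Pólya [23] showed in 1918 that it holds $n$ non-attacking queens precisely when $\gcd(n,6)=1$. A century later Luria [17] bounded the number of placements by $((1+o(1))n/e^3)^n$, and Bowtell and Keevash [6] proved the matching lower bound. (For the ordinary board, see Simkin [24].) Bowtell and Keevash ended by asking about higher dimensions.

Let $d\ge2$ and $\mathcal V_d=\{-1,0,1\}^d\setminus\{0\}$. Two queens on $\mathbb Z_n^d$ attack each other if their difference is a multiple of some $v\in\mathcal V_d$. At most $n^{d-1}$ non-attacking queens can be placed, and we write $T_d(n)$ for the number of placements of this size. A linear construction going back to Klarner [15] shows that $T_d(n)>0$ if all prime factors of $n$ exceed $2^d$. Halberstam, Lee and Schildkraut [12] have just proved the converse. They list three questions on the toroidal problem that remain open, one of which is to count the configurations.

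**Theorem 1.1.** *Fix $d\ge2$ and put $k=(3^d-1)/2$. As $n\to\infty$ through integers whose prime factors all exceed $2^d$,*
$$T_d(n)=\Big((1+o(1))\frac n{e^{k-1}}\Big)^{n^{d-1}}.$$
*Moreover, there is $\epsilon=\epsilon(d)>0$ such that, for all large such $n$, any non-attacking placement with at most $\epsilon n$ queens in each plane spanned by two directions of attack extends to one with $n^{d-1}$ queens.*

For $d=2$ the count is the main theorem of [6]. The second statement then says that any $\epsilon n$ non-attacking queens can be completed, which is the toroidal analogue of a theorem of Glock, Munhá Correia and Sudakov [11].

Another of the questions concerns the *hyperplane queens* introduced by Nudelman [21] in 1995. Here $x$ and $y$ attack each other if $v\cdot x=v\cdot y$ for some $v\in\mathcal V_d$. Nudelman showed that $n$ of these can be placed if $n$ has no prime factor below $2^d$, and cannot if it has one below $2d$. We close this gap for large $n$.

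**Theorem 1.2.** *Fix $d\ge2$, put $k=(3^d-1)/2$ and let $n$ be sufficiently large. Then $n$ non-attacking hyperplane queens can be placed on $\mathbb Z_n^d$ if and only if all prime factors of $n$ exceed $2d$. In that case there are $((1+o(1))n^{d-1}/e^{k-1})^n$ placements.*

When $n$ has a prime factor between $2d$ and $2^d$, none of these placements is a coset of a subgroup. So here, unlike for ordinary queens, linear constructions give the wrong answer to the existence problem.

The remaining question asks for the maximum number $M_d(n)$ of non-attacking queens when $T_d(n)=0$. Monsky [19] answered it for $d=2$, and [12] points to partial progress by Williams for $d>2$.

**Theorem 1.3.** *For all $d,a\ge2$ there is $K$ with the following property. Suppose that $n>1$ is not divisible by the $a$th power of any prime, and let $j$ be least such that $2^j$ exceeds the smallest prime factor of $n$. If $j\le d$, then*
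$$n^{d-j}\le n^{d-1}-M_d(n)\le Kn^{d-j}.$$

### 1.2 Reformulation as a matching problem

Let $\Gamma$ be an abelian group of order $N$, and let $H_1,\dots,H_k$ be distinct subgroups, each of order $D$. We call the elements of $\Gamma$ *cells*, the cosets of $H_i$ *lines of direction $i$*, and the cosets of $H_i+H_j$ with $i\ne j$ *planes*. Let $V$ be the set of lines. Regarding each cell as an edge joining the $k$ lines through it, we obtain a $k$-uniform $D$-regular hypergraph on $V$.

A *perfect matching of* $W\subseteq V$ is a set of cells that meets each line of $W$ exactly once and meets no other line. Thus a perfect matching of $V$ is a common transversal of the subgroups.

For $\phi:\Gamma\to\mathbb R$ define $\partial\phi:V\to\mathbb R$ by $\partial\phi(v)=\sum_{x\in v}\phi(x)$. Let $\mathcal L=\partial\mathbb Z^\Gamma$, and call $W$ *divisible* if $1_W\in\mathcal L$. Any set with a perfect matching is divisible. Divisibility is the solvability of a linear system over $\mathbb Z$, so it can be checked one prime at a time, and in polynomial time.

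Call $B\subseteq V$ *$\epsilon$-sparse* if, for all $i\neq j$, it contains at most an $\epsilon$ proportion of the lines of direction $i$ in each coset of $H_i+H_j$. Our main result is that divisibility is the only obstruction, even after a sparse set of lines is deleted.

**Theorem 1.4.** *For each $k\ge3$ there is $C$ such that for each $\delta\in(0,1)$ there are $\epsilon,N_0>0$ with the following property. Suppose that $N\ge N_0$ and*
$$|H_i\cap H_j|\le D/(\log N)^C\qquad\text{for all }i\ne j.$$
*If $W\subseteq V$ is divisible and $V\setminus W$ is $\epsilon$-sparse, then $W$ has at least $((1-\delta)D/e^{k-1})^{|W|/k}$ perfect matchings.*

Results of this kind were known for particular systems of subgroups. Besides [6], we mention the work of Eberhard, Manners and Mrazović [8] and of Müyesser and Pokrovskiy [20] on the three directions of a group table. Keevash's theory of designs [13] covers coordinate subgroups of a product, but does not cover queens. All of these use an explicit description of the divisibility conditions. Kuperberg, Lovett and Peled [16] proved a general lattice criterion, but it produces structures covering each constraint many times.

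### 1.3 Strategy overview

We reserve a sparse set $X$ of lines and build an absorber $A^*$ such that $A^*\cup X'$ has a perfect matching for every divisible $X'\subseteq X$. We cover most other lines by a random greedy process, which supplies the count as in [5, 6], and we cover the rest using $X$. This outline follows the proofs of the existence of designs by Delcourt and Postle [7] and Keevash [14], with a regularity boost as in [10]. From [14] we also take the ideas of first finding an integral absorber and of using random copies of one sparse structure.

The main difficulty is the integral absorber. We need a sparse family of short vectors in $\mathcal L$ which represents every divisible subset of $X$ with small coefficients. In [6] the corresponding task is handled by explicit calculation, after an iterative process has moved the uncovered lines close to the origin. In [14] it relies on the torsion having bounded exponent, which already fails for Pólya's problem.

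We argue in the dual, with functions $\theta$ from lines to $\mathbb R/\mathbb Z$. We find a sparse family such that the extent to which $\theta$ fails to vanish on it controls the extent to which $\theta$ fails to vanish on all cells. This is a one-sided, locally sparse relative of the Cayley graph sparsifiers of [2, 3], and we prove it directly. We deduce that the lattice of relations in the family has no short dual vector. A transference argument of Banaszczyk [1] then gives small coefficients.

**Organisation.** Section 2 fixes notation, and Section 3 develops the local moves that we use. We build the absorber in Section 4 and prove Theorem 1.4 in Section 5. The results on queens are deduced in Section 6.

## 2. Definitions, notation and preliminaries

Until Section 6 we work in the setting of Theorem 1.4. Put
$$\kappa=\max_{i\ne j}\frac{|H_i\cap H_j|}D,\qquad \eta=\kappa^c,\qquad p=\eta^{1/(5k)},$$
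where $c=c(k)\le1/(8k)$ is a small positive constant. Every plane has at least $D/\kappa$ cells. We take $\epsilon$ small in terms of $k$ and $\delta$, and then $N$ large.

Constants in $O(\cdot)$ depend only on $k$, and not on $c$ or $C$. We write $a\lesssim b$ for $a\le(\log N)^{O(1)}b$. For functions, both inequalities and absolute values are pointwise. Since $p\le(\log N)^{-cC/(5k)}$, choosing $C$ large ensures that every quantity below which is $\lesssim p$ is $o(1/\log N)$.

We identify sets and multisets with their indicator functions, and write $[x]$ and $[v]$ for the indicators of a cell and a line. We write $\mu(S)=\sum_{x\in S}\mu(x)$. A *chain* is an element $\phi\in\mathbb Z^\Gamma$, and its *length* is $\|\phi\|_1$. Put $\mathbb T=\mathbb R/\mathbb Z$, and let $\|t\|$ be the distance from $t$ to the nearest integer. For $\theta\in\mathbb T^U$ and $b\in\mathbb Z^U$ put $\theta(b)=\sum_u b(u)\theta(u)$.

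### 2.1 Probabilistic bounds

An event holds *with high probability* (whp) if it fails with probability $N^{-\omega(1)}$. We take union bounds over $N^{O(1)}$ such events without comment.

**Lemma 2.1** (Freedman [9]). *Suppose that a martingale has increments of absolute value at most $b$, and conditional variances with sum at most $s$. Then the probability that it ever moves by $t$ from its initial value is at most $2\exp(-t^2/(2s+2bt))$.*

In particular, if $Y_1,Y_2,\ldots\in[0,b]$ have successive conditional expectations with sum at most $m$, then
$$\mathbb P\Big(\sum Y_i\ge2m\Big)\le2e^{-m/(4b)}.\tag{2.1}$$

**Lemma 2.2.** *Let $U$ be a random set of lines, chosen independently, and let $S$ be a line or a plane. For $x\in S$ let $Y_x\in[0,k]$ depend only on which lines through $x$, other than $S$ itself, belong to $U$. Then whp the average of the $Y_x$ is within $\kappa^{1/3}$ of its mean.*

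*Proof.* A line $v\ne S$ affects the average by at most $k|v\cap S|/|S|\le k\kappa$, and these effects have sum at most $k^2$. McDiarmid's inequality [18] bounds the failure probability by $2\exp(-2\kappa^{-1/3}/k^3)$. ∎

## 3. Key structural properties of the coset hypergraph

### 3.1 Planes and sparse sets

For $\mu:\Gamma\to\mathbb R$ and $\beta:V\to\mathbb R_{\ge0}$ define
$$\|\mu\|_*=\max_{P\text{ a plane}}\frac{D\,|\mu|(P)}{|P|},\qquad \bar\beta(x)=\frac1D\sum_{v\ni x}\beta(v),\qquad\|\beta\|_*=\|\bar\beta\|_*.$$
For $I\subseteq[k]$ let $A_I$ be the operator averaging over cosets of $H_I=\sum_{i\in I}H_i$, and put $\mathcal A=\sum_{I\subseteq[k]}A_I$. As $A_IA_{I'}=A_{I\cup I'}$, we have $\mathcal A^2\mu\le3^k\mathcal A\mu$ for $\mu\geq0$.

**Fact 3.1.**

1. *We have $\|A_I\mu\|_*\le\|\mu\|_*$. If $|I|\ge2$ then $|A_I\mu|\le\|\mu\|_*/D$.*
2. *Let $X\subseteq V$. If $\|X\|_*\le\alpha$ then $X$ is $\alpha$-sparse, and if $X$ is $\alpha$-sparse then $\|X\|_*\le k\alpha$.*
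3. *If each line of $X$ contains a cell of the multiset $\mu$, then $\|X\|_*\le k\|\mu\|_*$.*
4. *Let $z$ be uniform on a line of direction $i$, and let $j\ne i$. Then the line $z+H_j$ takes each value with probability at most $\kappa$, and $\mathbb E\beta(z+H_j)\le\|\beta\|_*$ for every $\beta\ge0$.*

*Proof.* For (1), $A_I\mu$ is an average of translates of $\mu$, and if $|I|\ge2$ then each coset of $H_I$ is a disjoint union of planes.

The first part of (2) is immediate. For the second, consider the union of the lines of $X$ of direction $l$. Its density in a plane $P$ equals its density in $P+H_l$. This is at most $\alpha$, since $P+H_l$ is a union of cosets of $H_l+H_i$ for some $i\ne l$.

For (3), use $\bar X\le\sum_iA_{\{i\}}\mu$. For (4), note that $z+H_j$ is uniform among the lines of direction $j$ in a coset of $H_i+H_j$. ∎

We call a random line *fresh* if it has the two properties in (4). A mixture of fresh lines is fresh.

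### 3.2 Zero-sum configurations

Given a cell $x$ and cells $z_i\in x+H_i$ for $i\in[k]$, put $x_I=x+\sum_{i\in I}(z_i-x)$. Then $x_I$ and $x_{I\cup\{j\}}$ lie on the same line of direction $j$, so
$$\partial\sum_{I\subseteq[k]}(-1)^{|I|}[x_I]=0.$$
These cubes play the part of the zero-sum configurations in [6].

Write a chain as $\phi=\sum_a e_a[x_a]$, with $\|\phi\|_1$ terms and signs $e_a=\pm1$. A *pairing* is a collection of disjoint pairs $\{(a,i),(b,i)\}$ with $e_a=-e_b$ and $x_a+H_i=x_b+H_i$. Given a pairing, choose each $z_{a,i}\in x_a+H_i$ uniformly at random. The choices are independent, except that paired indices share one variable. Form the cube $(x_{a,I})_I$ for each $a$, and put
$$\phi'=\sum_ae_a\sum_{I\ne\emptyset}(-1)^{|I|+1}[x_{a,I}].\tag{3.1}$$
Then $\partial\phi'=\partial\phi$, and $x_{a,I}$ is uniform on $x_a+H_I$. We call $\phi'$ the *splitting* of $\phi$ if the pairing is empty, and a *rerouting* of $\phi$ if the pairing is maximal.

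Define a linear map $\sigma:\mathbb R^V\to\mathbb R^\Gamma$ by
$$\sigma[v]=\sum_{I:\ \min I=i}(-1)^{|I|+1}A_I\overline{[v]}\qquad\text{for $v$ of direction $i$}.$$
By Fact 3.1(1),
$$|\sigma b|\le\overline{|b|}+2^k\big\||b|\big\|_*/D.\tag{3.2}$$

**Lemma 3.2.** *If $\phi'$ is a rerouting of $\phi$, then $\mathbb E\phi'=\sigma\partial\phi$ and*
$$\mathbb E|\phi'|\le\nu(\phi):=\overline{|\partial\phi|}+\sum_{|I|\ge2}A_I|\phi|.$$
*In particular, $\partial\sigma b=b$ for every $b\in\partial\mathbb R^\Gamma$.*

*Proof.* If $i\in I$, then $A_I[x]=A_I\overline{[x+H_i]}$. This gives the formula for $\mathbb E\phi'$. Applying $\partial$ gives the last statement, by linearity.

In (3.1), the terms with $|I|=1$ coming from paired indices cancel. By maximality, a line $v$ carries exactly $|\partial\phi(v)|$ unpaired indices, and each contributes a uniform cell of $v$. The bound follows. ∎

A second use of (3.1) turns a chain into a difference of matchings. Write $b^\pm$ for the positive and negative parts of $b$.

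**Lemma 3.3.** *Let $\phi$ have length $O(1)$. There are random multisets $M^\pm$ of $O(1)$ cells, and a random set $J$ of lines through these cells, such that:*

1. *$\mathbb E(M^++M^-)\le O(1)\mathcal A|\phi|$;*
2. *$\mathbb P(J\cap X\ne\emptyset)=O(\|X\|_*)$ for every $X\subseteq V$;*
3. *with probability $1-O(\kappa)$, we have $\partial M^\pm=(\partial\phi)^\pm+1_J$.*

We call $(M^+,M^-,J)$ a *filling* of $\phi$. It is *proper* if the event in (3) holds.

*Proof.* First split $\phi$. Of any two terms of the splitting, one depends on a variable, of direction $i$ say, on which the other does not. Conditional on all other variables, its lines in directions other than $i$ are fresh. So with probability $1-O(\kappa)$, no two terms share more than one line.

Now reroute the result, and use the notation of (3.1) for this second stage. Delete the paired terms with $|I|=1$, and let $M^\pm$ consist of the remaining terms of each sign. This gives (1).

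List the lines $x_{a,I}+H_j$ with $I\ne\emptyset$ and $j\notin I$. When $(a,i)$ and $(b,i)$ are paired, count $(a,\{i\},j)$ and $(b,\{i\},j)$ as a single entry. Let $J$ be the set of listed lines. They are fresh, which gives (2).

Each entry accounts for one incidence with a term of $M^+$ and one with a term of $M^-$. The only other incidences are those of the unpaired $z_{a,i}$ with $x_a+H_i$, and these contribute $(\partial\phi)^\pm$. So for (3) it suffices that the entries are distinct lines.

Assume the event in the first paragraph. Then no two terms are paired in more than one direction, so two entries of the same direction depend on different sets of variables. One of them is therefore fresh conditional on the other, and they coincide with probability at most $\kappa$. ∎

### 3.3 Clones and greedy embedding

A *negative clone* of a line $v$ is obtained by choosing a uniform cell of $v$ and taking the other $k-1$ lines through it. A *positive clone* is obtained by replacing each line of a negative clone by an independent negative clone of that line.

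The lines of a clone $T$ are fresh. Two of them either have different directions or are fresh conditional on one another, so they are distinct with probability $1-O(\kappa)$. We then call $T$ *proper*. In that case the chosen cells, with suitable signs, form a chain $\gamma_T$ with
$$\partial\gamma_T=1_T-[v]\quad(T\text{ positive}),\qquad \partial\gamma_T=1_T+[v]\quad(T\text{ negative}).\tag{3.3}$$
The multiset of chosen cells has expectation at most $\mathcal A\overline{[v]}$.

By a *task* we mean a random clone or filling, together with an event called *success*. A task $t$ has a multiset $\mu_t$ of $O(1)$ cells. It also has a set $J_t$ of *new lines*, namely the clone itself or the set $J$ of the filling.

**Lemma 3.4.** *Consider finitely many tasks, each with success probability at least $\omega$. Suppose that $\|\sum_t\mathbb E\mu_t\|_*\le\alpha$, where $\kappa^{1/2}\le\alpha=o(\omega^2)$. Then there are successful outcomes for which the $J_t$ are pairwise disjoint and $\|\sum_t\mu_t\|_*\le4\alpha/\omega$.*

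*Proof.* Treat the tasks in turn, stopping if the chosen cells have norm greater than $4\alpha/\omega$. Before stopping, the new lines chosen so far have norm $o(\omega)$, by Fact 3.1(3). So the next task succeeds and avoids them with probability at least $\omega/2$. Sample it conditional on this event.

For each plane $P$, the conditional expectations of $\mu_t(P)$ have sum at most $2\alpha|P|/(\omega D)$. This bound is at least $\kappa^{-1/2}$. By (2.1), whp we never stop. ∎

## 4. The absorber

The aim of this section is the following theorem.

**Theorem 4.1.** *Let $X\subseteq W$ with $\|X\|_*\le p$. There is $A^*\subseteq W\setminus X$ with $\|A^*\|_*\lesssim p$ such that $A^*\cup X'$ has a perfect matching for every divisible $X'\subseteq X$.*

A *family* is a finite list of chains $\phi_a$ of length $O(1)$, with weights $\lambda_a\ge0$. It is *unweighted* if all weights are $1$. Its *cell load* is $\sum\lambda_a|\phi_a|$, and its *line load* is $\sum\lambda_a|\partial\phi_a|$. It is *light on* $U\subseteq V$ if its cell load $\mu$ satisfies $\|\mu\|_*\lesssim p$ and its line load is $\lesssim1_U$.

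Most of the work lies in an integral version of Theorem 4.1.

**Theorem 4.2.** *Let $X\subseteq V$ with $\|X\|_*\le p$. There are $R\subseteq V$ with $\|R\|_*\le2kp$ and an unweighted family $\mathcal F$, light on $X\cup R$, such that for every divisible $X'\subseteq X$ some subfamily $\mathcal F'$ satisfies $1_{X'}=\sum_{\phi\in\mathcal F'}\partial\phi$.*

The set $W$ plays no part here. We move into $W$ in Section 4.4, using clones.

### 4.1 Frames

A *frame* is a set $U\subseteq V$ together with a choice, for each $v\notin U$, of a cell of $v$ whose other lines all belong to $U$. Let $g[v]$ be the indicator of this cell, put $g[v]=0$ for $v\in U$, and extend linearly. Define
$$\rho b=b-\partial gb,\qquad\hat\rho\phi=\phi-g\partial\phi.$$
Then $\rho$ is a projection of $\mathbb Z^V$ onto $\mathbb Z^U$, it maps $\mathcal L$ into $\mathcal L$, and $\partial\hat\rho=\rho\partial$. We add subscripts when several frames are in use.

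The frame *accepts* $\beta:V\to[0,1]$ if $\|g\beta\|_*\le p\log^2N$ and $\partial g\beta\le\log^2N$ on $U$. Since $|\hat\rho\phi|\le|\phi|+g|\partial\phi|$ and $|\rho b|\le(|b|+\partial g|b|)1_U$, we have the following.

> **(P)** Suppose that $U$ accepts $\beta$. If a family has cell load of norm $\lesssim p$ and line load $\lesssim\beta+1_U$, then its image under $\hat\rho$ is light on $U$.

A *random frame* is formed by putting each line in $U$ independently with probability $p$, and then choosing the cells independently and uniformly among those allowed.

**Lemma 4.3.** *Fix $\beta:V\to[0,1]$ with $\|\beta\|_*\le2kp$. Then whp the random frame exists, satisfies $\|U\|_*\le2kp$, and accepts $\beta$.*

*Proof.* Let $\xi_x(v)$ indicate that all lines through $x$ other than $v$ are in $U$. Define $\xi_x(u,v)$ in the same way, with two exceptions. By Lemma 2.2, Fact 3.1(4) and $\kappa^{1/3}\le p^k$, whp $\|U\|_*\le2kp$, and every line $u$ and plane $P$ satisfy
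$$\sum_{x\in u}\xi_x(u)\ge\tfrac12p^{k-1}D,\qquad \sum_{x\in P}\sum_{v\ni x}\beta(v)\xi_x(v)=O(p^k|P|),$$
$$\sum_{x\in u}\ \sum_{v\ni x,\,v\ne u}\beta(v)\xi_x(u,v)=O(p^{k-1}D).$$
Fix such a $U$. Then the frame exists, and a cell $x\in v$ is chosen for $v$ with probability at most $2\xi_x(v)/(p^{k-1}D)$. Hence $\mathbb E(g\beta)(P)=O(p|P|/D)$, and $\mathbb E(\partial g\beta)(u)=O(1)$ for $u\in U$. Now apply (2.1). ∎

Call a frame *good* if $\|U\|_*\le2kp$ and it accepts the constant function $p$. For a good frame put
$$w_U=p/D+\bar U.$$
Then $\|w_U\|_*=O(p)$, and $\partial w_U\le1_U+O(p)$ by Fact 3.1(4). So (P) gives:
$$\text{the chains $\hat\rho[x]$, with weights $w_U(x)$, form a family light on $U$.}\tag{4.1}$$
In the other direction, Fact 3.1(1) shows that every family light on $U$ satisfies
$$\sum_a\lambda_a\nu(\phi_a)\lesssim w_U.\tag{4.2}$$

### 4.2 Sparsification

We now replace the weighted family in (4.1) by an unweighted one. Random sampling achieves this up to an additive error. The next lemma exchanges that error for a small exceptional set.

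**Lemma 4.4.** *Let $b_x\in\mathbb Z^U$ for $x\in\Gamma$, and put $s_x(\theta)=\sin^2(\pi\theta(b_x))$. Let $w,w'\ge0$ satisfy*
$$\sum_x w(x)s_x(\theta)\le\sum_x w'(x)s_x(\theta)+\Delta\qquad\text{for all }\theta\in\mathbb T^U.$$
*Then there is $Z\subseteq\Gamma$ with $w(Z)\le8\Delta$ such that*
$$\sum_{x\notin Z}w(x)s_x(\theta)\le4\sum_x w'(x)s_x(\theta)\qquad\text{for all }\theta\in\mathbb T^U.$$

*Proof.* Let $\Psi\subseteq[0,1]^\Gamma$ be the closure of the set of finite products $\psi(x)=\prod_l(1-s_x(\theta_l))$. Put $a(\psi)=\sum_x w(x)(1-\psi(x))$, and define $a'(\psi)$ similarly using $w'$.

Given a finite product, let $\theta=\sum_le_l\theta_l$, where the $e_l$ are independent and equal $0,1,-1$ with probabilities $\frac12,\frac14,\frac14$. Then $\psi(x)=\mathbb E\cos(2\pi\theta(b_x))$, so $1-\psi(x)=2\mathbb Es_x(\theta)$. Hence $a\le a'+2\Delta$ throughout $\Psi$.

Choose $\psi\in\Psi$ maximising $a-2a'$. Comparison with the constant function $1$ gives $a(\psi)\ge2a'(\psi)$, and so $a(\psi)\le4\Delta$. For any $\theta$, comparison with $x\mapsto\psi(x)(1-s_x(\theta))$, which also lies in $\Psi$, gives
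$$\sum_x w(x)\psi(x)s_x(\theta)\le2\sum_x w'(x)\psi(x)s_x(\theta).$$
Thus $Z=\{x:\psi(x)<1/2\}$ is as required. ∎

**Lemma 4.5.** *Let $U$ be a good frame and $1\le K\lesssim1$. There are $F,Z\subseteq\Gamma$ such that the unweighted family $(\hat\rho[x])_{x\in F}$ is light on $U$,*
$$w_U(Z)=O\Big(\frac{\log N}K\Big)\frac{pN}D,$$
*and for every $\theta\in\mathbb T^U$,*
$$\sum_{x\notin Z}w_U(x)\|\theta(\rho\partial[x])\|^2\le O(1)\sum_{x\in F}\|\theta(\rho\partial[x])\|^2.$$

*Proof.* Put each $x$ in $F$ independently with probability $2Kw_U(x)$, which is $O(K\kappa)<1$. Lightness holds whp by (4.1) and (2.1).

Let $b_x=\rho\partial[x]$, and fix $\theta$. As $1-e^{-s}\ge s/2$ on $[0,1]$,
$$\mathbb E\exp\Big(-\sum_{x\in F}s_x(\theta)\Big)\le\exp\Big(-K\sum_xw_U(x)s_x(\theta)\Big).$$
So by Markov's inequality, with probability at least $1-N^{-3|U|}$,
$$K\sum_xw_U(x)s_x(\theta)\le\sum_{x\in F}s_x(\theta)+3|U|\log N.$$
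We may therefore choose $F$ so that lightness holds, and this inequality holds for all $N^{2|U|}$ points $\theta$ with coordinates in $N^{-2}\mathbb Z/\mathbb Z$. Rounding an arbitrary $\theta$ to such a point changes each $s_x$ by $O(N^{-2})$. Thus Lemma 4.4 applies with $w=Kw_U$, $w'=1_F$ and $\Delta=4|U|\log N$. To finish, use $|U|\le2kpN/D$ and $4\|t\|^2\le\sin^2\pi t\le\pi^2\|t\|^2$. ∎

The set $Z$ might contain whole planes, so we cannot simply add it to $F$. We remove it by combining several translates.

**Proposition 4.6.** *Let $\|X\|_*\le p$. There are a good frame $R$ accepting $1_X$, and an unweighted family $\mathcal S$ of at most $N^2$ chains, light on $R$, such that for every $\theta\in\mathbb T^R$,*
$$\sum_xw_R(x)\|\theta(\rho_R\partial[x])\|^2\lesssim\sum_{\phi\in\mathcal S}\|\theta(\partial\phi)\|^2.\tag{4.3}$$

*Proof.* Let $t=\lceil\log^2N\rceil$. Choose random frames $R,U$ and uniform elements $\tau_1,\dots,\tau_t\in\Gamma$, all independently. Let $U_j$ be the frame $U$ translated by $\tau_j$, with maps $g_j,\rho_j,\hat\rho_j$. Apply Lemma 4.3 to each of $R$ and $U$, conditional on the other choices. Whp both frames are good, $R$ accepts $1_X$ and every $1_{U_j}$, and every $U_j$ accepts $1_R$.

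*Step 1: avoiding the exceptional set.* Let $\phi$ be a chain of length at most $k+1$, and write $\phi^\tau$ for its translate by $-\tau$. The $N$ translates, each with weight $p/D$, have cell load $O(p/D)$ and line load $O(p)$. By (P) and (4.2),
$$\frac pD\sum_\tau\nu(\hat\rho_U\phi^\tau)\le(\log N)^{c_0}w_U$$
for some $c_0=c_0(k)$.

Take $F,Z$ from Lemma 4.5 with $K=(\log N)^{c_0+2}$, as functions of $U$ alone. Let $F_j,Z_j$ be their translates by $\tau_j$. The average over $\tau$ of $\nu(\hat\rho_U\phi^\tau)(Z)$ is then $o(1)$. So, given $U$, each $j$ independently has probability at least $1/2$ of satisfying
$$\nu(\hat\rho_j\phi)(Z_j)\le1/2.\tag{4.4}$$
Thus whp every chain of length at most $k+1$ satisfies (4.4) for some $j$. Fix an outcome with all the properties so far.

*Step 2: the family.* Let $\mathcal S$ consist, for each $j\le t$, of the chains
$$\hat\rho_Rg_j[v]\quad(v\in R),\qquad\hat\rho_R\hat\rho_j[y]\quad(y\in F_j).$$
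Fix $j$. Before $\hat\rho_R$ is applied, these chains have cell load of norm $\lesssim p$ and line load $\lesssim1_{U_j}+1_R$. For the first kind this holds because $U_j$ accepts $1_R$, and for the second it holds by Lemma 4.5. By (P), $\mathcal S$ is light on $R$.

*Step 3: the inequality.* Fix $\theta\in\mathbb T^R$, and define $\theta_j\in\mathbb T^{U_j}$ by $\theta_j(u)=\theta(\rho_R[u])$. Put $\phi_x=\hat\rho_R[x]$ and $b_x=\partial\phi_x$. Choose $j=j(x)$ for which $\phi_x$ satisfies (4.4). Applying $\rho_R$ to the identity $b_x=\rho_jb_x+\partial g_jb_x$ gives
$$\theta(b_x)=\theta_j(\rho_jb_x)+\sum_{v\in R}b_x(v)\,\theta(\partial\hat\rho_Rg_j[v]).\tag{4.5}$$
We have $\|b_x\|_1=O(1)$, and $\sum_xw_R(x)|b_x|\lesssim1_R$ by (4.1). So by Cauchy–Schwarz, the sum over $v$ in (4.5) makes an acceptable contribution to (4.3).

For the other term, let $\chi$ be a rerouting of $\hat\rho_j\phi_x$. Then $\rho_jb_x=\sum_y\chi(y)\rho_j\partial[y]$. By Lemma 3.2 and (4.4), $\chi$ vanishes on $Z_j$ with probability at least $1/2$. Applying Cauchy–Schwarz on this event and taking expectations, we get
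$$\|\theta_j(\rho_jb_x)\|^2\le O(1)\sum_{y\notin Z_j}\nu(\hat\rho_j\phi_x)(y)\,\|\theta_j(\rho_j\partial[y])\|^2.$$
For each $j$, the chains $\hat\rho_j\phi_x$ with weights $w_R(x)$ form a family light on $U_j$, by (4.1) and (P). Hence (4.2) and Lemma 4.5 give
$$\sum_{x:\,j(x)=j}w_R(x)\|\theta_j(\rho_jb_x)\|^2\lesssim\sum_{y\notin Z_j}w_{U_j}(y)\|\theta_j(\rho_j\partial[y])\|^2\lesssim\sum_{y\in F_j}\|\theta_j(\rho_j\partial[y])\|^2.$$
Finally, $\theta_j(\rho_j\partial[y])=\theta(\partial\hat\rho_R\hat\rho_j[y])$. Summing over $j$ proves (4.3). ∎

### 4.3 Finding integral decompositions

For a lattice $\Lambda\subseteq\mathbb R^m$, let $\Lambda^*$ be its dual within its real span. The following transference bound comes from Banaszczyk's method [1]; see also [22]. We include the proof.

**Lemma 4.7.** *Suppose that every non-zero $y\in\Lambda^*$ has $\|y\|_\infty\ge\alpha>0$. Then every point of the span of $\Lambda$ is within $\ell_\infty$-distance $\alpha^{-1}\log(8m)$ of $\Lambda$.*

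*Proof.* Write $G_s(S)=\sum_{y\in S}e^{-\pi\|y\|_2^2/s^2}$. For $z$ in the span, Poisson summation gives
$$G_s(\Lambda+z)=c_s\sum_{y\in\Lambda^*}e^{-\pi s^2\|y\|_2^2}\cos(2\pi\langle y,z\rangle),\tag{4.6}$$
where $c_s>0$. In particular $G_s(\Lambda+z)\le G_s(\Lambda)$.

Let $u$ be in the span with $\|u\|_2\le1$, and let $r>0$. If $\langle u,y\rangle\ge r$, then $\|y\|_2^2\ge r^2+\|y-ru\|_2^2$. So such points of $\Lambda+z$ have total $G_s$-mass at most $e^{-\pi r^2/s^2}G_s(\Lambda)$. Let $u$ range over the projections of the $2m$ signed coordinate vectors, and put $h=\sqrt{\log(8m)/\pi}$. We obtain
$$G_s(\{y\in\Lambda+z:\|y\|_\infty\ge hs\})\le\tfrac14G_s(\Lambda).\tag{4.7}$$

Take $s=h/\alpha$. Applying (4.7) to $\Lambda^*$ with parameter $1/s$ and $z=0$ gives $G_{1/s}(\Lambda^*\setminus\{0\})\le1/3$. By (4.6), $G_s(\Lambda+z)\ge\frac12G_s(\Lambda)$ for every $z$ in the span. Then (4.7) shows that $\Lambda+z$ contains a point with $\|y\|_\infty<h^2/\alpha$. ∎

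Take $R$ and $\mathcal S$ from Proposition 4.6, keep the notation $b_x=\rho_R\partial[x]$, and let
$$\Lambda=\Big\{\lambda\in\mathbb Z^{\mathcal S}:\sum_\phi\lambda_\phi\partial\phi=0\Big\}.$$
Its span consists of all real solutions of the same equation.

**Lemma 4.8.** *Every non-zero $y\in\Lambda^*$ satisfies $1\lesssim\|y\|_\infty$.*

*Proof.* We may assume that $\|y\|_\infty\le1/4$. The map $\lambda\mapsto\langle y,\lambda\rangle\bmod1$ on $\mathbb Z^{\mathcal S}$ vanishes on $\Lambda$. It therefore defines a character of the group generated by the $\partial\phi$, and this extends to $\mathbb Z^R$. So there is $\theta\in\mathbb T^R$ with $\theta(\partial\phi)\equiv y_\phi$ for all $\phi\in\mathcal S$.

Let $Y(x)\in(-\frac12,\frac12]$ represent $\theta(b_x)$. By (4.3),
$$\sum_xw_R(x)Y(x)^2\lesssim\|y\|_2^2.$$
For $\phi\in\mathcal S$ let $\phi'$ be a rerouting, and put $u_\phi=\langle Y,\phi'\rangle$. Then
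$$u_\phi\equiv\theta(\rho_R\partial\phi')=\theta(\partial\phi)\equiv y_\phi\pmod 1.$$
So either $u_\phi=y_\phi$ or $|u_\phi|\ge3/4$. In both cases,
$$|u_\phi-y_\phi|\le2u_\phi^2\le O(1)\sum_x|\phi'(x)|Y(x)^2.$$
By Lemma 3.2 and (4.2), it follows that $\sum_\phi\mathbb E|u_\phi-y_\phi|\lesssim\|y\|_2^2$.

Lemma 3.2 also gives $\mathbb Eu_\phi=\langle Y,\sigma\partial\phi\rangle$, which is linear in $\partial\phi$. Since $\sum_\phi y_\phi\partial\phi=0$, we have $\sum_\phi y_\phi\mathbb Eu_\phi=0$. Therefore
$$\|y\|_2^2=\sum_\phi y_\phi(y_\phi-\mathbb Eu_\phi)\lesssim\|y\|_\infty\|y\|_2^2.\qquad∎$$

*Proof of Theorem 4.2.* Let $X'\subseteq X$ be divisible, and put $b=\rho_R1_{X'}$. Then $b\in\mathcal L$, and $|b|\lesssim1_R$ because $R$ accepts $1_X$. We solve
$$b=\sum_{\phi\in\mathcal S}\lambda_\phi\partial\phi\tag{4.8}$$
first in integers, then in small real numbers, and finally in small integers.

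By (4.3), any $\theta$ vanishing on every $\partial\phi$ vanishes on every $b_x$. It then vanishes on $b$, which is an integer combination of the $b_x$. Since characters separate points of an abelian group, (4.8) has an integer solution.

Next, let $z\in\mathbb R^R$. Apply (4.3) to $\theta=tz$, multiply by $t^{-2}$ and integrate over $t>0$. As $\int_0^\infty\|tu\|^2t^{-2}\,dt$ is a fixed positive multiple of $|u|$, we obtain
$$\sum_xw_R(x)|\langle z,b_x\rangle|\lesssim\sum_\phi|\langle z,\partial\phi\rangle|.$$
We have $b=\rho_R\partial\sigma b=\sum_x(\sigma b)(x)b_x$, and $|\sigma b|\lesssim w_R$ by (3.2). Thus $|\langle z,b\rangle|\lesssim\sum_\phi|\langle z,\partial\phi\rangle|$ for every $z$. By the separating hyperplane theorem, (4.8) has a real solution with $\|\lambda\|_\infty\lesssim1$.

The two solutions differ by a point of the span of $\Lambda$. By Lemmas 4.7 and 4.8, we can add an element of $\Lambda$ to the integer solution so that $\|\lambda\|_\infty\le K'$. Here $K'\lesssim1$ is an integer independent of $X'$.

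Let $\mathcal F$ consist of $K'$ copies of each of $\phi$ and $-\phi$ for every $\phi\in\mathcal S$, together with $g_R[v]$ for each $v\in X$. This family is light on $X\cup R$. Since $1_{X'}=b+\sum_{v\in X'}\partial g_R[v]$, it has the required property. ∎

### 4.4 Building and using the absorber

*Proof of Theorem 4.1.* Take $R$ and $\mathcal F$ from Theorem 4.2. Let $r\lesssim1$ be a positive integer bounding the line load of $\mathcal F$.

For each $v\in X\cup R$ choose $r$ positive and $r$ negative clones, all proper, pairwise disjoint and contained in $W\setminus X$. This is possible by Lemma 3.4 with $\omega=1/2$, as each task fails with probability $O(\kappa+\epsilon+p)$. The cells used have norm $\lesssim p$. Hence so does the union $A_1$ of the clones.

We define three kinds of *block*.

1. The union of any positive clone and any negative clone of the same line.
2. A line $v\in X$ together with any of its negative clones.
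3. For each $\phi\in\mathcal F$, a set $Y_\phi$ consisting of $(\partial\phi)^+(v)$ positive and $(\partial\phi)^-(v)$ negative clones of each $v$. By the choice of $r$, we may take the sets $Y_\phi$ to be pairwise disjoint.

By (3.3), each block $Y$ satisfies $1_Y=\partial\chi_Y$ for a chain $\chi_Y$ of length $O(1)$. Namely, we add the chains $\gamma_T$ of its clones, and in case (3) we also add $\phi$. Each clone lies in at most $r+2$ blocks, so $\|\sum_Y|\chi_Y|\|_*\lesssim p$.

By Lemmas 3.3 and 3.4, the $\chi_Y$ have proper fillings whose sets $J_Y$ are pairwise disjoint and contained in $W\setminus(X\cup A_1)$. Their union has norm $\lesssim p$. Properness says that both $J_Y$ and $Y\cup J_Y$ have perfect matchings. Put $A^*=A_1\cup\bigcup_YJ_Y$.

Now let $X'\subseteq X$ be divisible. Take $\mathcal F'$ from Theorem 4.2 and select the blocks $Y_\phi$ with $\phi\in\mathcal F'$. For each $v$, the number of unused negative clones exceeds the number of unused positive clones by exactly $1_{X'}(v)$. So we can select further blocks of the first two kinds to obtain a partition of $A_1\cup X'$. Use the perfect matching of $Y\cup J_Y$ for each selected block, and that of $J_Y$ for each other block. Together these form a perfect matching of $A^*\cup X'$. ∎

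## 5. The random greedy count

In Sections 5.1 and 5.2, $W'$ is any divisible set with $\|V\setminus W'\|_*\le2k\epsilon$. A cell is *available* if all its lines belong to $W'$.

### 5.1 Restoring regularity

**Lemma 5.1.** *There is $f:\Gamma\to\mathbb R$ with $\partial f=1_{W'}$ which equals $(1+O(\epsilon))/D$ on available cells and vanishes elsewhere.*

*Proof.* Let $f_0$ equal $1/D$ on available cells and $0$ elsewhere. Put $b=1_{W'}-\partial f_0$. Then $b\in\partial\mathbb R^\Gamma$, and $b$ is supported on $W'$. By Fact 3.1(4), $|b|=O(\epsilon)$. Thus $\partial\sigma b=b$ and $|\sigma b|=O(\epsilon/D)$.

For $v\notin W'$, at least half of the cells of $v$ have all their other lines in $W'$. Let $z_v$ be uniform among these cells. For each cell $x$ put
$$\phi_x=[x]-\sum_{v\ni x,\ v\notin W'}[z_v],$$
so that $\partial\phi_x$ is supported on $W'$. Given $\phi_x$, take a filling conditioned to be proper with $J\subseteq W'$, which is an event of probability at least $1/2$. Let $\chi_x=M^+-M^-$. Then $\chi_x$ is supported on available cells, $\partial\chi_x=\partial\phi_x$, and $\mathbb E|\chi_x|\le O(1)\mathcal A[x]$.

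Put $f=f_0+\sum_x(\sigma b)(x)\mathbb E\chi_x$. Since $\sum_x\mathcal A[x]$ is the constant function $2^k$, we have $|f-f_0|=O(\epsilon/D)$. Also
$$\partial(f-f_0)=b-\sum_{v\notin W'}b(v)\,\mathbb E\partial[z_v]=b.\qquad∎$$

### 5.2 Details of the process

**Lemma 5.2.** *Put $m=|W'|/k$. There are at least $((1-O(\epsilon))D/e^{k-1})^m$ matchings of available cells for which the uncovered part of $W'$ is $2\eta$-sparse.*

*Proof.* Take $f$ from Lemma 5.1. Two distinct lines share $f$-weight at most $2\kappa$, and $m\ge N/(2D)\ge1/(2\kappa)$.

We choose $m'=\lceil(1-\eta)m\rceil$ cells in turn. After $i$ steps, let $W_i$ be the uncovered part of $W'$, and let $f_i$ be the restriction of $f$ to cells with all their lines in $W_i$. The next cell is chosen with probability proportional to $f_i$. Put $q_i=1-i/m$, so that $q_i\ge\eta/2$ for $i\le m'$. We track two kinds of variable.

- For $v\in W'$, we track $f_i(v)/q_i^{k-1}$. Once $v$ is covered, this variable keeps the last value it had while $v$ was uncovered.
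- For each set $T$ consisting of the lines of direction $j$ in a coset of $H_j+H_{j'}$, with $j'\neq j$, we track $|T\cap W_i|/(q_i|T\cap W'|)$. Note that $|T\cap W'|\ge1/(2\kappa)$.

All variables start at $1$. Let $\delta_i$ be their maximum distance from $1$ at step $i$, and stop if $\delta_i>1/2$. Put $\kappa'=\kappa\eta^{-k}\le\kappa^{7/8}$, and note that $1/(q_im)=O(\kappa')$.

Before stopping we have $f_i(\Gamma)=(1\pm\delta_i)q_i^km$. So a given line of $W_i$ is covered at the next step with probability $(1+O(\delta_i))/(q_im)$. Two given lines are both covered with probability $O(\kappa')/(q_im)$. Hence a remaining cell of $v$ is lost while $v$ stays uncovered with probability
$$\frac{k-1+O(\delta_i+\kappa')}{q_im}.$$
The main terms of these losses are cancelled by the change in normalisation, since $(q_i/q_{i+1})^s=1+(s+O(\kappa'))/(q_im)$ for $s\in\{1,k-1\}$. In one step, a surviving line loses weight at most $2k\kappa$, and $T$ loses at most one line. Thus, conditional on the past, each tracked variable $Y$ satisfies
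$$|\mathbb E\Delta Y|=\frac{O(\delta_i+\kappa')}{q_im},\qquad|\Delta Y|=O(\kappa'),\qquad\mathbb E|\Delta Y|=\frac{O(1)}{q_im}.$$

We have $\sum_{i<m'}1/(q_im)\le\log(2/\eta)$. So the martingale part of $Y$ has total conditional variance $O(\kappa'\log(2/\eta))$. By Lemma 2.1, whp every martingale part stays within $\kappa^{1/3}$ of zero. On this event, up to and including the stopping time,
$$\delta_i\le2\kappa^{1/3}+O(1)\sum_{l<i}\frac{\delta_l}{q_lm}.$$
The discrete Gronwall inequality gives $\delta_i\le2\kappa^{1/3}(2/\eta)^{O(1)}$. This is at most $\kappa^{1/4}$ if $c$ is small enough. So the process finishes, and $W_{m'}$ is $2\eta$-sparse.

Any one such run has probability at most $\prod_{i<m'}(1+O(\epsilon))/(Dq_i^km)$. Each matching arises from at most $m'!$ runs. The number of matchings is therefore at least
$$\frac12\big((1-O(\epsilon))D\big)^{m'}\cdot\frac{m^{m'}}{m'!}\cdot\prod_{i<m'}q_i^k.$$
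Here $\prod_{i<m'}q_i\ge m!/m^m\ge e^{-m}$ and $m^{m'}/m'!\ge e^{m-o(m)}$. Also $D^{m'}=D^me^{-o(m)}$, since $\eta\log N=o(1)$. The lemma follows. ∎

### 5.3 Proof of the main result

*Proof of Theorem 1.4.* Choose $X_0\subseteq W$ by including each line independently with probability $p^2$. By Lemma 2.2 and Fact 3.1(4), we can fix $X_0$ so that $\|X_0\|_*\le2kp^2$ and every line contains at least $p^{2k}D$ cells whose other lines all belong to $X_0$.

By Lemma 3.4, the lines of $X_0$ have pairwise disjoint negative clones in $W\setminus X_0$, whose union has norm $O(p^2)$. Let $X$ consist of $X_0$ and these clones. Then $X$ has a perfect matching and $\|X\|_*\le p$.

Take $A^*$ from Theorem 4.1. It has a perfect matching, by the case $X'=\emptyset$. Hence $W'=W\setminus(X\cup A^*)$ is divisible, and $\|V\setminus W'\|_*\le2k\epsilon$.

Let $M_1$ be any matching counted by Lemma 5.2. Apply Lemma 3.4 with $\omega=p^{2k}$ and $\alpha=2k\eta$ to give the uncovered lines of $W'$ disjoint negative clones inside $X_0$. The corresponding cells extend $M_1$ to a matching covering $W'$ and part of $X$. The uncovered part $X'$ of $X$ is divisible, because $W'\cup X$ is. So $A^*\cup X'$ has a perfect matching, and we obtain a perfect matching of $W$.

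We can recover $M_1$ from this perfect matching as its set of cells with all lines in $W'$. Thus distinct choices of $M_1$ give distinct perfect matchings. Finally, $|W\setminus W'|\lesssim p|W|$, so replacing $|W'|$ by $|W|$ in the exponent of Lemma 5.2 costs a factor $e^{o(|W|)}$. Taking $\epsilon$ small in terms of $\delta$ completes the proof. ∎

## 6. Queens and concluding remarks

### 6.1 Counting and completing configurations

For upper bounds we use a theorem of Luria [17, Theorem 3.1]. For fixed $k$, a $k$-uniform $D$-regular hypergraph on $M$ vertices, with $D\to\infty$ and pair degrees $o(D)$, has at most $((1+o(1))D/e^{k-1})^{M/k}$ perfect matchings.

Let $\Gamma=\mathbb Z_n^d$, and take one direction from each pair $\pm v$ in $\mathcal V_d$. The matrix formed by two distinct directions has a $2\times2$ minor equal to $\pm1$ or $\pm2$. So $\kappa\le2/n$, both for the subgroups $\langle v\rangle$ and for the subgroups $\{x:v\cdot x=0\}$. Theorem 1.4 therefore applies to both systems for large $n$.

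*Proof of Theorem 1.1.* Use the subgroups $\langle v\rangle$. The form $\sum_i2^{i-1}x_i$ takes a non-zero value of absolute value less than $2^d$ on each $v\in\mathcal V_d$. Its kernel modulo $n$ is therefore a perfect matching of $V$, so $V$ is divisible. Theorem 1.4 and Luria's bound give the count.

Given a partial placement as in the statement, the occupied lines form an $\epsilon$-sparse set with divisible complement. So Theorem 1.4 also gives a completion. ∎

*Proof of Theorem 1.2.* Necessity is [21, Theorem 11]. Suppose that all prime factors of $n$ exceed $2d$. By Theorem 1.4 and Luria's bound, it is enough to find an integer-valued function with sum $1$ on every hyperplane $v\cdot x=a$.

Define rational numbers $c_y$, for $y\in\{-1,0,1\}^d$, by the identity of Laurent polynomials
$$\sum_yc_yX^y=\sum_{S\subseteq[d]}(-1)^{|S|}\binom{2|S|}{|S|}^{-1}\prod_{i\in S}(2-X_i-X_i^{-1}).$$
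Setting every $X_i=1$ gives $\sum_y c_y=1$. For $v\in\mathcal V_d$, substitute $X_i=X^{v_i}$. The constant term of $(2-X-X^{-1})^s$ is $\binom{2s}s$, so
$$\sum_{y:\,v\cdot y=0}c_y=\sum_{S\subseteq\operatorname{supp}v}(-1)^{|S|}=0.\tag{6.1}$$

Put $f=\sum_yc_y\sum_{t\in\mathbb Z_n}[ty]$, and consider its sum over a hyperplane $v\cdot x=a$. If $v\cdot y\ne0$, then $v\cdot y$ is a unit modulo $n$, so $y$ contributes $c_y$. The remaining $y$ contribute $0$ in total, by (6.1). So every hyperplane sum is $1$.

Now $(2d)!f$ is integer-valued with all sums $(2d)!$, while the constant function $1$ has all sums $n^{d-1}$. These two numbers are coprime, so an integer combination has all sums $1$. ∎

To justify the remark after Theorem 1.2, suppose that a placement is a coset of a subgroup. Projection to the first coordinate shows that the subgroup is cyclic, say $\langle y\rangle$. Every $v\cdot y$ must be a unit. So the $2^d$ subset sums of the coordinates of $y$ are distinct modulo each prime factor of $n$.

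### 6.2 Largest partial configurations

*Proof of Theorem 1.3.* The board is a disjoint union of $n^{d-j}$ boards of dimension $j$. By [12], each holds at most $n^{j-1}-1$ queens. This gives the lower bound.

For the upper bound we may assume that $n$ is large. Choose $\xi_1,\dots,\xi_j\in\mathbb Z^d$, depending only on $d$ and $j$, such that $\det(\xi_s\cdot v_t)_{s,t\le r}\ne0$ whenever $1\le r\le j$ and $v_1,\dots,v_r\in\mathcal V_d$ are linearly independent over $\mathbb Q$. This is possible because each determinant is a non-zero polynomial in the $\xi_s$.

Write $n=qm$, where $m$ is the largest divisor of $n$ coprime to all these determinants. Then $\gcd(q,m)=1$, and $q$ is bounded in terms of $d$ and $a$. We have $\Gamma=\mathbb Z_q^d\times\mathbb Z_m^d$, and each line is a product of two lines of the same direction.

The map $\Xi=(\xi_1,\dots,\xi_j):\mathbb Z_m^d\to\mathbb Z_m^j$ is surjective, and it is injective on each plane because $j\ge2$. The set $S=\{x:\xi_1\cdot x=0\}$ meets each line of $\mathbb Z_m^d$ once, and is a union of fibres of $\Xi$. Delete fewer than $q$ fibres to obtain $S'$ with $q$ dividing $|S'|$.

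Let $W$ be the set of lines whose second factor meets $S'$. Its complement is $(q/m)$-sparse. A perfect matching of $W$ has size
$$q^{d-1}|S'|\ge n^{d-1}-q^jn^{d-j}.$$
So by Theorem 1.4 it suffices to show that $W$ is divisible.

Clearly $q1_W=\partial(1\otimes1_{S'})\in\mathcal L$, so it is enough to show that $m^d1_W\in\mathcal L$. We may use coefficients in $\mathcal O=\mathbb Z[e^{2\pi i/m}]$, since $\mathbb Z$ is a direct summand of its additive group. Write
$$m^d1_{S'}=\sum_\chi a_\chi\chi,$$
where $a_\chi\in\mathcal O$ and $\chi$ ranges over the characters factoring through $\Xi$. The line sums of $\chi$ in direction $v$ vanish unless $\chi(v)=1$. So it suffices to find $h_\chi:\mathbb Z_q^d\to\mathcal O$ with all line sums equal to $a_\chi$ in each direction with $\chi(v)=1$. We then have $\partial\sum_\chi h_\chi\otimes\chi=m^d1_W$.

For trivial $\chi$ we have $a_\chi=|S'|$, and we take the constant $|S'|/q$. For non-trivial $\chi$, the relevant directions have rank less than $j$, as otherwise their images under $\Xi$ would generate $\mathbb Z_m^j$.

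Let $\ell$ be a prime factor of $q$. There are coordinates $i_1,\dots,i_r$, with $r<j$, such that projection to them is injective on the span of the relevant directions modulo $\ell$. On each relevant direction, the form $\sum_s2^{s-1}x_{i_s}$ takes a non-zero value of absolute value less than $2^{j-1}\le\ell$. By the Chinese remainder theorem, some linear form modulo $q$ takes a unit value on every relevant direction. Take $h_\chi$ to be $a_\chi$ times the indicator of its kernel. ∎

### 6.3 Concluding remarks

Theorem 1.4 applies equally to other sets of directions. For example, the directions $(1,0,0)$, $(0,1,0)$, $(1,\pm1,0)$ and $(0,0,1)$ describe pandiagonal Latin squares, or equivalently ordered partitions of the torus into $n$ queens configurations. When $\gcd(n,6)=1$, the equation $z=x+2y$ gives one such square. It follows that there are $((1+o(1))n/e^4)^{n^2}$ of them.

Some largeness assumption is needed in Theorem 1.4. For hyperplane queens on $\mathbb Z_7^3$ we found an integer weighting above. However, the $28$ toroidal $7$-queens configurations are all affine, so a placement would have to be a coset of a subgroup, and we saw that this is impossible. We do not know whether $(\log N)^C$ in Theorem 1.4 can be replaced by a constant depending only on $k$.

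Finally, we expect Theorem 1.3 to hold for all $n$, with $K$ depending only on $d$. Our proof does not cover integers divisible by arbitrarily high powers of small primes. By Theorem 1.4, it would suffice to find a sparse set of $O(n^{d-j})$ lines with divisible complement.
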